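\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic completeness with slowly decaying random potentials]{Asymptotic completeness for many-body Schr\"odinger operators with slowly decaying random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quantum particles in $\R^d$, $d\ge3$, and random potentials of size $|x|^{-\alpha}$ whose derivatives decay no faster than the potentials do. We prove that the unmodified channel wave operators almost surely exist and are complete. For random pair forces in $\R^3$, this holds for three particles if $\alpha>1/2$ and for any number of particles if $\alpha\ge3/4$. For a random external field and pair potentials $O(|x|^{-d/(d-1)})$, it holds for any number of particles if $\alpha>1/2$. The main step is a many-body smoothing estimate that is uniform at thresholds. No smallness or spectral assumptions are made.
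\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the long-time behavior of two many-body Hamiltonians. One describes $N$ particles in $\R^d$ that interact in pairs,
\begin{equation}\label{H1}
H=-\sum_{i=1}^N\frac{\Delta_i}{2m_i}+\sum_{i<j}V_{ij}(x_i-x_j),
\end{equation}
and is always taken with the center of mass removed. In the other, the particles also feel an external field:
\begin{equation}\label{H2}
H=-\sum_{i=1}^N\frac{\Delta_i}{2m_i}+\sum_{i<j}V_{ij}(x_i-x_j)+\sum_{i=1}^NU_i(x_i).
\end{equation}
Throughout, $d\ge3$ and the potentials are real and bounded.

For one particle, Simon conjectured that $\int|x|^{1-d}V^2dx<\infty$ preserves the absolutely continuous spectrum. Becker and Yang \cite{BY} have disproved this, so some structure is needed besides size. Denisov \cite{Den17} showed that oscillation is such a structure. He obtained Green's function asymptotics, and wave operators for the wave equation, and noted that random potentials of size $|x|^{-1/2-\eps}$ have the required oscillation. He asked whether the wave operators are complete and whether the Schr\"odinger evolution can be treated. We take up completeness for the Schr\"odinger evolution, for random potentials and any number of particles:

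\smallskip
\emph{If the potentials are random and decay more slowly than $|x|^{-1}$, is every state asymptotically a superposition of freely moving bound clusters?}
\smallskip

Fix independent real random variables $\xi_j$ with $\mathbb E\xi_j=0$ and $|\xi_j|\le1$. Fix points $y_j\in\R^d$, repetitions allowed, such that the number of $j$ with $y_j$ in any unit ball is uniformly bounded. We write $V\in\cP(\alpha)$ if
\begin{equation}\label{class}
V=S+\sum_j\xi_j\phi_j,\qquad |S(y)|\le C\la y\ra^{-2\alpha},\qquad |\phi_j|+|\nabla\phi_j|\le C\la y_j\ra^{-\alpha},
\end{equation}
where $S$ and $\phi_j\in C^1(\R^d)$ are real and nonrandom and $\supp\phi_j\subset B_1(y_j)$. Each potential has its own $S$ and $\phi_j$. Thus two potentials may coincide, and they may also be independent.

For a partition $a$ of the particles into clusters, let $H_a$ be $H$ without the potentials that join different clusters. (In \eqref{H2}, the origin counts as a particle that does not move.) Let $P_a$ be the projection onto the states in which every cluster is in a superposition of bound states. We say that $H$ is \emph{asymptotically complete} if all the limits
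\begin{equation}\label{wave}
W_a^\pm=\mathop{\text{s-lim}}_{t\to\pm\infty}e^{itH}e^{-itH_a}P_a
\end{equation}
exist and, for each sign, their ranges are mutually orthogonal and span the Hilbert space. In that case $H$ has no singular continuous spectrum.

\begin{theorem}\label{thA}
Let $H$ be given by \eqref{H1} with $V_{ij}\in\cP(\alpha)$. Suppose that either
\[
\alpha\ge\frac d{2(d-1)},\qquad\text{or}\qquad \alpha>\frac12\ \text{ and }\ N\le d.
\]
Then $H$ is asymptotically complete almost surely.
\end{theorem}

\begin{theorem}\label{thB}
Let $H$ be given by \eqref{H2} with arbitrary $N$. Suppose that $U_i\in\cP(\alpha)$ with $\alpha>1/2$, and that the $V_{ij}$ are nonrandom with $|V_{ij}(y)|\le C\la y\ra^{-d/(d-1)}$. Then $H$ is asymptotically complete almost surely.
\end{theorem}

The potentials may be large. Subsystems may have infinitely many bound states, as well as eigenvalues or resonances at thresholds. The phases in \eqref{wave} need no long-range correction.

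Asymptotic completeness for potentials $O(|y|^{-1-\eps})$ is due to Sigal and Soffer \cite{SS}; see also Graf \cite{G}, Yafaev \cite{Y} and Skibsted \cite{Sk}. Derezi\'nski \cite{Der} proved it, with modified wave operators, for potentials $O(|y|^{-\mu})$, $\mu>\sqrt3-1$, whose gradient is $O(|y|^{-1-\mu})$. In \eqref{class}, by contrast, $y\cdot\nabla V$ is typically unbounded when $\alpha<1$, so the commutators on which these proofs rest are not available. For one particle in a random potential with $\alpha>1/2$, Bourgain \cite{Bo} obtained absolutely continuous spectrum and wave operators on $\mathbb Z^2$. Continuum models were studied by Rodnianski and Schlag \cite{RS} and Denisov \cite{Den04,Den17}. We know of no earlier completeness theorem for interacting particles with such potentials.

The proof shows that the random potential at distance $D$ can be ignored for a time $D^\nu$ with $\nu>1$. For one free particle, estimates of this type go back to Schlag, Shubin and Wolff \cite{SSW} and to \cite{Bo}. We borrow from Black, Drogin and Hern\'andez \cite{BDH} the idea of deriving them from matrix concentration. The variance in this argument is governed by the time for which a relative position $x_i-x_j$ can stay in a unit ball. For free particles, this is controlled by Kato smoothing \cite{K,IO}. Our main task is to control it when the particles belong to large, weakly bound clusters.

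A cluster of size $R$ and total momentum $k$ passes a given point in time $R/k$. By the uncertainty principle, a given member of the cluster is in a given unit ball with probability at most $k^d$. This is enough if $k^{d-1}R\le1$. Otherwise the passage takes time at most $R^{d/(d-1)}$. If $2\alpha>d/(d-1)$, the forces at distance $R$ can be ignored for that long, and we can pass to a smaller cluster. The collisions that occur in the meantime are handled by lemma \ref{transfer}, which combines Graf's convex function with a frequency localization.

We prove no optimality statements. The exponent $1/2$ is the one in Bourgain's theorem, and it is where the first Born approximation stops converging. We do not know whether it can replace $3/4$ in theorem \ref{thA} when $d=3$ and $N\ge4$. We also do not treat the deterministic oscillating class of \cite{Den17}.

\bigskip
{\bf Notation}
\begin{itemize}
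\item $\la y\ra=(1+|y|^2)^{1/2}$, $p=-i\nabla$, and $\chi_\Omega$ is the indicator of $\Omega$. The symbol $\|\cdot\|$ is the $L^2$ norm or the operator norm, and $\cH^l$ is the Sobolev space.
\item The spectral parameter is $z=E+i\eta$ with $|E|\le E_0$ and $0<\eta\le1$. The number $E_0$ is fixed but arbitrary.
\item $A\lesssim B$ means $A\le CB$, and $A\preceq B$ means $A\le C(\log(4/\eta))^CB$. Constants may depend on $E_0$, on the system and on the realization of $\{\xi_j\}$. They do not depend on $z$, on length scales, or on the vectors being estimated. The positive number $\eps$ may change from line to line.
\item For a self-adjoint $L$ and a bounded $W$, put
\[
\|u\|_{L,z}=\||L-z|^{1/2}u\|,\qquad [W]_{L,z}=\||L-z|^{-1/2}W|L-z|^{-1/2}\|.
\]
Norms of this kind were used by Haberman and Tataru \cite{HT} for the free Laplacian.
\item The letter $D$ takes the values $1,2,4,\dots$ and, when this is said, $\infty$.
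\end{itemize}

\section{Part 1. Smoothing estimates and random tails}

\subsection{Formulation of main results}

We treat both operators at once. Let $X=(\R^d)^n$, and let $e$ run over a finite set whose elements we call \emph{bonds}. Each bond carries a nonzero map $\pi_ex=\sum_i\ell_{e,i}x_i\in\R^d$ with real coefficients. We assume that the kernels $X_e$ intersect in $\{0\}$, and put
\begin{equation}\label{general}
H=-\Delta+\sum_eV_e(\pi_ex),\qquad V_e=S_e+\sum_j\xi_j\phi_{e,j}\in\cP(\alpha),\qquad\alpha>1/2.
\end{equation}
After rescaling by the masses, \eqref{H1} has this form with $n=N-1$, and \eqref{H2} with $n=N$.

Let $X_a$ run over all intersections of the spaces $X_e$, including $X_o=X$ and $X_*=\{0\}$. Put $X^a=X_a^\perp$ and $|a|=d^{-1}\dim X^a$, and split $x=x^a+x_a$, $p=p^a+p_a$ accordingly. Write $b\le a$ if $X_a\subset X_b$, and $e\le a$ if $X_a\subset X_e$. Then
\[
H_a=-\Delta+\sum_{e\le a}V_e(\pi_ex)=H^a+p_a^2,
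\]
where $H^a$ acts on $L^2(X^a)$ and is again of the form \eqref{general}. We set $H^o=0$ on $\mathbb C$. The projection $P_a$ is the projection onto the pure point subspace of $H^a$, tensored with the identity.

We truncate the potentials by
\[
V_{e,D}=S_e\chi_{|y|\le D}+\sum_{|y_j|\le D}\xi_j\phi_{e,j},\qquad H_{a,D}=-\Delta+\sum_{e\le a}V_{e,D}(\pi_ex),\qquad H_{a,\infty}=H_a.
\]
Thus $V_{e,D}$ is supported in $|y|\le2D$. When $L=H_{a,D}$ we write $\|u\|_{a,D,z}$ and $[W]_{a,D,z}$. We also need
\[
Z_{e,D}(y)=D^{-1}\sum_{D<|y_j|\le2D}\xi_j\,y\cdot\nabla\phi_{e,j}(y).
\]

{\bf Definition.} The operator $H_a$ has property $(T_\nu)$ if for every $E_0$ there is $\eps>0$ such that
\[
[(V_{e,2D}-V_{e,D})(\pi_ex)]_{a,D,z}+[Z_{e,D}(\pi_ex)]_{a,D,z}\lesssim D^{-\eps}\qquad\text{for }e\le a,\ \ \eta\ge D^{-\nu}.
\]

Since $[W]_{L,z}\le\|W\|/\eta$, property $(T_0)$ always holds, and nonrandom potentials in $\cP(\alpha)$ have $(T_\nu)$ for every $\nu<2\alpha$.

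For $1<\nu\le3/2$, define the increasing sequence
\[
\sigma_0=2,\qquad\sigma_{k+1}=1+\sigma_k/\nu.
\]
The first result is deterministic.

\begin{theorem}\label{smooth}
Let $1<\nu\le3/2$. Suppose that $H_b$ has $(T_\nu)$ for all $b\le a$, that $\sigma=\sigma_{|a|}\le d$, and that $e\not\le a$. Then for all balls $B\subset\R^d$ of radius $r\ge1$, all $D\le\infty$ and all $z$,
\[
\|\chi_B(\pi_ex)u\|^2\preceq r^\sigma\|u\|_{a,D,z}^2.
\]
\end{theorem}

For $r=1$ this says that $\chi_B(\pi_ex)$ is Kato smooth up to time $1/\eta$ at bounded energies, with a logarithmic loss. No energies are excluded.

\begin{theorem}\label{tails}
Under the assumptions of theorem \ref{thA} or theorem \ref{thB}, there is $\nu>1$ such that almost surely every $H_a$ has property $(T_\nu)$.
\end{theorem}

We first collect properties of the norms. Then we construct operators that separate the clusters, and finally we prove the two theorems.

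\subsection{Basic estimates for the norms}

Here $L,L',L_k$ are Schr\"odinger operators with uniformly bounded potentials. By the spectral theorem,
\begin{equation}\label{elem}
\eta\|u\|^2\le\|u\|_{L,z}^2\le\|u\|\,\|(L-z)u\|,\qquad \|u\|_{L,z}\lesssim\|u\|_{\cH^1}\lesssim\|u\|_{L,z}+\|u\|.
\end{equation}
If $z'=E+i\eta'$ with $\eta'\ge\eta$, then
\begin{equation}\label{elem2}
|L-z|\le|L-z'|\le|L-z|+\eta',\qquad |L-z'|\le(\eta'/\eta)|L-z|.
\end{equation}
For $\eta\le t\le1$, call $u$ a \emph{$t$-packet} if $u=\chi_{[E-t,E+t]}(L)u$. For such $u$ we have $\|u\|_{\cH^2}\lesssim\|u\|$ and $\|(L-z)u\|\le2t\|u\|$.

\begin{lemma}\label{norms}
{\rm(a)} Let $Y$ be linear. If $\|Yu\|^2\le Kt\|u\|^2$ for all $t$-packets, and $\|Yu\|^2\le K\|u\|_{\cH^1}^2$ for all $u$, then $\|Yu\|^2\preceq K\|u\|_{L,z}^2$.

{\rm(b)} Let $\sum_k(|J_k|^2+\eta^{-2}|\nabla J_k|^2+\eta^{-2}|\Delta J_k|^2)\lesssim1$ pointwise, and let the potentials of $L_k$ and $L$ agree on $\supp J_k$. Then $\sum_k\|J_ku\|_{L_k,z}^2\lesssim\|u\|_{L,z}^2$.

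{\rm(c)} If $[L'-L]_{L,z}\le1/2$, then $\|u\|_{L,z}^2\lesssim\log(4/\eta)\|u\|_{L',z}^2$.
\end{lemma}

\begin{proof}
(a) Split $u$ into $O(\log(4/\eta))$ packets on which $|L-z|$ is comparable to $t$, and a part with $|L-E|>1$. For the last part, $\|u\|_{\cH^1}\lesssim\|u\|_{L,z}$.

(b) We have $\sum\|J_ku\|^2\lesssim\|u\|^2$. Since $\eta\|u\|_{\cH^1}\lesssim\|(L-z)u\|$, we also have $\sum\|(L_k-z)J_ku\|^2\lesssim\|(L-z)u\|^2$. Interpolate between these bounds (the Heinz inequality).

(c) For $\zeta=E+is$ with $s\ge\eta$, we have $L'-\zeta=|L-\zeta|^{1/2}(U+Y)|L-\zeta|^{1/2}$, where $U$ is unitary and $\|Y\|\le1/2$. Hence $\operatorname{Im}(L'-\zeta)^{-1}\le2|L-z|^{-1}$. Now
\[
|L'-z|^{-1}\lesssim\int_\eta^\infty\frac{ds}{(L'-E)^2+s^2}.
\]
For $s\le1$ the integrand is $s^{-1}\operatorname{Im}(L'-\zeta)^{-1}$. For $s\ge1$ it is at most $C((L-E)^2+s^2)^{-1}$, because $L'-L$ is bounded. Therefore $|L'-z|^{-1}\lesssim\log(4/\eta)|L-z|^{-1}$, and we take inverses.
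\end{proof}

\begin{lemma}\label{compare}
If $H_a$ has $(T_\nu)$, then for $D\le D'\le\infty$ and $\eta\ge D^{-\nu}$,
\[
\|u\|_{a,D,z}\preceq\|u\|_{a,D',z}\preceq\|u\|_{a,D,z},\qquad[H_{a,D'}-H_{a,D}]_{a,D,z}\lesssim D^{-\eps}.
\]
\end{lemma}

\begin{proof}
For bounded $D$ all these norms are equivalent to the $\cH^1$ norm. So let $D$ be large, and note that $\log(4/\eta)\lesssim\log D$. Take $\eps$ from $(T_\nu)$, put $L=H_{a,D}$ and $L'=H_{a,D'}$, and suppose that $[L'-L]_{L,z}\le D^{-\eps/2}$.

By lemma \ref{norms}(c), $\|u\|_{L,z}^2\lesssim\log(4/\eta)\|u\|_{L',z}^2$. So $[L-L']_{L',z}\le1/2$, and the reverse inequality holds as well. Consequently
\[
[H_{a,2D'}-L']_{L,z}\lesssim(D')^{-\eps}\log D.
\]
The sum of these bounds over $D'\ge D$ is less than $D^{-\eps/2}$. Thus our supposition propagates from $D'=D$ to all finite $D'$, and by norm convergence to $D'=\infty$.
\end{proof}

\subsection{Study of auxiliary operators}

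Fix $a\ne o$. In this subsection $b\le a$ and $e\le a$, and functions on $X^a$ are regarded as functions on $X$ through $x\mapsto x^a$. Put
\[
\Omega_b=\{x\in X^a:\ \pi_ex\ne0\text{ for all }e\not\le b\}.
\]
The open cones $\Omega_b$ with $b<a$ cover $X^a\setminus\{0\}$. Call a smooth real function $g$ on $X^a$ \emph{admissible} if there is $\tau>0$ such that $\nabla g(x)\in X_e$ whenever $|\pi_ex|\le\tau$. The next lemma is a version of the construction of Graf and Derezi\'nski \cite{G,Der,DG}.

\begin{lemma}\label{graf}
{\rm(a)} For a compact $K\subset X^a\setminus\{0\}$ there are admissible $g_b\in C_c^\infty(\Omega_b)$, $b<a$, with $g_b\ge0$, $\sum g_b\le1$, and $\sum g_b=1$ on $K$. For a compact $K\subset\Omega_b$ there is an admissible $g\in C_c^\infty(\Omega_b)$ equal to $1$ near $K$.

{\rm(b)} For each admissible $g\in C_c^\infty(X^a)$ there is an admissible convex $m$ such that $m-x\cdot\nabla m$ and all derivatives of $m$ of positive order are bounded, and
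\[
\nabla g\otimes\nabla g+\nabla m\otimes\nabla m\lesssim\nabla^2m,\qquad\pm\nabla^2g\lesssim\nabla^2m\qquad\text{on }\supp g.
\]
\end{lemma}

\begin{proof}
For small $\gamma>0$, let $\rho_o=0$ and $\rho_b=\gamma^{n+1-|b|}$ for $b\ne o$. Put
\[
\psi_b=(1+\rho_b+|x|^2-|x^b|^2)^{1/2},\qquad m_0=\max_b\psi_b,
\]
and let $\Xi_b$ be the open set where $b$ is the only maximizer. These sets cover $X^a$ up to a null set.

On $\Xi_b$, comparison with $\psi_o$ gives $|x^b|^2\le\rho_b$. If $e\not\le b$ and $X_c=X_b\cap X_e$, comparison with $\psi_c$ gives $|x^c|^2\ge\rho_c-\rho_b$. Since $|x^c|\lesssim|x^b|+|\pi_ex|$ and $\rho_b\le\gamma\rho_c$, we get $|\pi_ex|\ge2\tau$ on $\Xi_b$, for some $\tau=\tau(\gamma)>0$. On $\Xi_b$ we also have $\nabla m_0\in X_b$. Hence $\nabla m_0\in X_e$ almost everywhere on $\{|\pi_ex|<2\tau\}$.

Let $\varphi\ge0$ be an even mollifier supported in a ball of sufficiently small radius. Then $m=m_0*\varphi$ and $G=\frac12m_0^2*\varphi$ are admissible. The map $w=\nabla G$ satisfies $|w(x)-x|\le\sqrt\gamma$. Its derivative is symmetric, with range in $X_e$ near $X_e$. So $J\circ w$ is admissible for every smooth $J$. Composing an ordinary partition of unity or cutoff with $w$ proves (a).

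The function $m$ is convex. The boundedness claims follow because $\nabla m_0$ and $m_0-x\cdot\nabla m_0$ are bounded. Let $\Pi_b$ be the projection onto $X_b\cap X^a$, and $q_b=\chi_{\Xi_b}*\varphi$, so that $\sum q_b=1$. The Hessian of $m_0$ is a nonnegative measure that equals $\nabla^2\psi_b\ge\psi_b^{-3}\Pi_b$ on $\Xi_b$. Thus $\nabla^2m\gtrsim\sum q_b\Pi_b$ on compact sets.

Next, $\nabla m$ is a sum of vectors in $X_b$ of length at most $q_b$, so $\nabla m\otimes\nabla m\le\sum q_b\Pi_b$. If $\gamma$ is small, admissibility of $g$ gives $\nabla g\in X_b$ near $\supp q_b$. There $\nabla g=\Pi_b\nabla g$ and $\nabla^2g=\Pi_b\nabla^2g\,\Pi_b$. This proves (b).
\end{proof}

Lemma \ref{norms}(b) allows localization at scale $R$ when $\eta\ge1/R$. We need it for much smaller $\eta$, that is, for times in which the clusters may collide.

\begin{lemma}\label{transfer}
Let $g\in C_c^\infty(\Omega_b)$ be admissible and $g_R=g(x^a/R)$. There is $K$ such that
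\[
\|g_Ru\|_{b,D,z}\preceq\|u\|_{a,D,z}\qquad\text{if }R\ge KD\text{ and }\eta\ge R^{-3/2}.
\]
\end{lemma}

\begin{proof}
For large $K$, the potentials of $H_{a,D}$ and $H_{b,D}$ agree on $\supp g_R$. By lemma \ref{norms}(b) we may assume $\eta<1/R$. Take $m$ from lemma \ref{graf}(b), let $\chi$ be the indicator of $\supp g_R$, and put
\[
M=\tfrac12\bigl(\nabla m(x^a/R)\cdot p+p\cdot\nabla m(x^a/R)\bigr),\qquad\cB=(\nabla^2m(x^a/R))^{1/2}\nabla^a.
\]
Lemma \ref{graf}(b) gives
\begin{equation}\label{MB}
\|\chi Mv\|+R\,\|[\Delta,g_R]v\|\lesssim\|\cB v\|+R^{-1}\|v\|.
\end{equation}

\emph{Step 1. Commutators.} Let $L$ be either $H_{a,D}$ or $H_{b,D}$. The group $e^{isM}$ is induced by the flow of $\nabla m(x^a/R)$. It is uniformly bounded on $\cH^1$ for $|s|\lesssim R$. For large $K$ it commutes with the potential of $L$, because $m$ is admissible. So
\[
L_1:=i[L,M]=\frac2R\cB^*\cB-\frac1{2R^3}(\Delta^2m)(x^a/R),
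\]
and the iterated commutators $L_k=i[L_{k-1},M]$ are $O(R^{-k})$ as forms on $\cH^1$. For a $t$-packet, $|\la u,L_1u\ra|\le2\|Mu\|\,\|(L-E)u\|\lesssim t\|u\|^2$. Lemma \ref{norms}(a) yields
\begin{equation}\label{crude}
\|\cB u\|^2\preceq R\|u\|_{L,z}^2.
\end{equation}

We improve this where $M$ is small, using a monotone function of $M$ as an observable, in the spirit of \cite{SS}. Let $f(\lambda)=\int\hat f(s)e^{is\lambda}ds$ be real, with $\hat f$ bounded and compactly supported. Then $F(\lambda)=\int_0^\lambda f^2$ is bounded. Write $f_\kappa=f(M/\kappa)$, where $R\eta\le\kappa\le1$. For $s=s_1+s_2$ and $|s_1|+|s_2|\lesssim R$, Taylor's formula gives, as forms on $\cH^1$,
\begin{align*}
[L,e^{isM}]&=e^{isM/2}\bigl(sL_1+O(|s|^3R^{-3})\bigr)e^{isM/2},\\
e^{is_1M}L_1e^{is_2M}&=e^{isM/2}\bigl(L_1+\tfrac12(s_2-s_1)L_2+O(|s_2-s_1|^2R^{-3})\bigr)e^{isM/2}.
\end{align*}
Insert the first identity into $F(\lambda)=\int(\hat f*\hat f)(s)(is)^{-1}(e^{is\lambda}-1)ds$, and the second into $f_\kappa L_1f_\kappa$. The term with $L_2$ is antisymmetric in $s_1,s_2$ and integrates to zero. The main terms agree, so
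\[
\kappa^{-1}f_\kappa L_1f_\kappa=i[L,F(M/\kappa)]+O((\kappa R)^{-3}).
\]
Here $(\kappa R)^{-3}\le R^{-6}\eta^{-3}\le\eta$, because $\eta\ge R^{-3/2}$. Thus $\|\cB f_\kappa u\|^2\lesssim\kappa Rt\|u\|^2$ for $t$-packets. As $\kappa R\ge1$, lemma \ref{norms}(a) gives
\begin{equation}\label{low}
\|\cB f_\kappa u\|^2\preceq\kappa R\|u\|_{L,z}^2.
\end{equation}

\emph{Step 2. Decomposition.} Fix such an $f$ with $f(0)=1$. The function $h(\lambda)=(1-f(\lambda))/\lambda$ belongs to the same class, and $u-f_\kappa u=\kappa^{-1}Mh_\kappa u$. By \eqref{MB}, by \eqref{low} for $h$, and since $R^{-2}\le\eta$,
\begin{equation}\label{high}
\|\chi(u-f_\kappa u)\|^2\preceq(R/\kappa)\|u\|_{L,z}^2.
\end{equation}
Let $\kappa_i=2^iR\eta$, and choose $I$ with $1/2<\kappa_I\le1$. Write $u=\sum_{i=0}^{I+1}u_i$, where
\[
u_0=f_{\kappa_0}u,\qquad u_i=(f_{\kappa_i}-f_{\kappa_{i-1}})u\quad(1\le i\le I),\qquad u_{I+1}=u-f_{\kappa_I}u.
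\]
By \eqref{crude}--\eqref{high}, and by \eqref{elem} when $i=0$,
\[
\|\cB u_i\|^2\preceq\kappa_iR\|u\|_{L,z}^2,\qquad\|\chi u_i\|^2\preceq(R/\kappa_i)\|u\|_{L,z}^2.
\]
Decompose $v$ in the same way, and use these bounds with $L=H_{a,D}$ for $u$ and $L=H_{b,D}$ for $v$. In $\la v_i,[\Delta,g_R]u_j\ra$, let the antisymmetric operator $[\Delta,g_R]$ act on the factor with the smaller index, and apply \eqref{MB}. There are $O(\log^2(4/\eta))$ terms, so
\begin{equation}\label{bil}
|\la v,[\Delta,g_R]u\ra|\preceq\|v\|_{b,D,z}\|u\|_{a,D,z}.
\end{equation}

\emph{Step 3.} Let $u$ be a $t$-packet for $H_{a,D}$, and $w=g_Ru$. Then
\[
(H_{b,D}-z)w=g_R(H_{a,D}-z)u-[\Delta,g_R]u.
\]
Pair this with $v=(H_{b,D}-z)|H_{b,D}-z|^{-1}w$, which has the same $L^2$ norm and the same norm $\|\cdot\|_{b,D,z}$ as $w$. By \eqref{bil},
\[
\|w\|_{b,D,z}^2\preceq t\|u\|^2+t^{1/2}\|u\|\,\|w\|_{b,D,z}.
\]
So $\|w\|_{b,D,z}^2\preceq t\|u\|^2$, and lemma \ref{norms}(a) finishes the proof.
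\end{proof}

\begin{corollary}\label{split}
There is $K$ with the following property. Let $D\le R$ and $\eta\ge R^{-3/2}$. If a set $G\subset X$ satisfies $\|\chi_Gv\|^2\le\Lambda\|v\|_{b,D,z}^2$ for all $b<a$ and all $v$, then
\[
\|\chi_G\chi_{|x^a|\ge KR}\,u\|^2\preceq\Lambda\|u\|_{a,D,z}^2.
\]
\end{corollary}

\begin{proof}
Take the functions $g_b$ of lemma \ref{graf}(a) for the set $\{1\le|x^a|\le2\}$. Lemma \ref{transfer} then handles each shell $R'\le|x^a|\le2R'$ with $R'\ge KR$. The region $KR\le|x^a|\le1/\eta$ is covered by $O(\log(4/\eta))$ such shells. For $|x^a|\ge R_1:=\max(KR,1/\eta)$, apply lemma \ref{norms}(b) to $J_b(x^a/R_1)$, $b<a$. Here $J_b$ is smooth and supported in $\Omega_b$, and for $|x^a|\ge1$ the $J_b$ are homogeneous of degree zero and sum to $1$.
\end{proof}

\subsection{The proofs of main results}

\begin{proof}[Proof of theorem \ref{smooth}]
We argue by induction on $|a|$. Put $L=H_{a,D}$. Since $e\not\le a$, there is an orthonormal coordinate $y\in\R^d$ in $X_a$ such that $\pi_ex=cy+\pi_ex^a$ with $c>0$. The operator $L-p_y^2$ is bounded below and acts in the remaining variables. Let $cy_0$ be the center of $B$.

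\emph{Step 1. Reductions.} We split $u$ according to the size of $|p_y|$, which commutes with $L$. If $|p_y|$ exceeds a large constant, then $L-E\ge1$ and the claim is trivial. If $|p_y|\le\sqrt\eta$, Bernstein's inequality in $y$ gives
\[
\|\chi_B(\pi_ex)u\|^2\lesssim\min(1,r\sqrt\eta)^d\|u\|^2\le r^2\|u\|_{L,z}^2.
\]
There remain $O(\log(4/\eta))$ dyadic ranges. So we may assume that $k\le|p_y|<2k$ on $u$, with $k\lesssim1$.

We may also assume that $r\ge1/k$. Indeed, suppose $r<1/k$. A function of $y$ with frequencies $O(k)$ satisfies
\[
|u(y)|^2\lesssim k^d\int|u(y')|^2\la k(y-y')\ra^{-d-1}dy'.
\]
Hence $\|\chi_B(\pi_ex)u\|^2\lesssim(rk)^d\sup_{B'}\|\chi_{B'}(\pi_ex)u\|^2$, where $B'$ runs over balls of radius $1/k$. It remains to note that $(rk)^dk^{-\sigma}\le r^\sigma$, because $\sigma\le d$.

\emph{Step 2. The free coordinate.} If $u$ is a $t$-packet and $\rho\ge1$, then
\begin{equation}\label{free}
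\|\chi_{|y-y_0|\le\rho}\,u\|^2\lesssim(\rho t/k)\|u\|^2.
\end{equation}
To see this, diagonalize $L-p_y^2$, and let $\zeta$ be dual to $y$. Then $|\zeta|^2$ is confined to an interval of length $2t$. Split the support according to which coordinate of $\zeta$ is largest in absolute value. If it is $\zeta_1$, then for fixed values of the others, $\zeta_1$ lies in a set of measure $O(t/k)$. The Cauchy--Schwarz inequality and Plancherel's theorem bound the squared norm of $u$ on each hyperplane $y_1=\text{const}$ by $C(t/k)\|u\|^2$. This proves \eqref{free}. By lemma \ref{norms}(a), for general $u$,
\begin{equation}\label{free2}
\|\chi_{|y-y_0|\le\rho}\,u\|^2\preceq(\rho/k)\|u\|_{L,z}^2.
\end{equation}
For $a=o$ this proves the theorem, since $r/k\le r^2$.

Let $\theta(y)$ be a smooth cutoff at scale $\rho\ge1/k$ around $y_0$. For a $t$-packet, \eqref{free} applied to $u$ and $\nabla_yu$ gives $\|\theta u\|\,\|[\Delta_y,\theta]u\|\lesssim t\|u\|^2$. So $\|\theta u\|_{L,z}^2\lesssim t\|u\|^2$ by \eqref{elem}. For general $u$, lemma \ref{norms}(a), \eqref{elem2} and \eqref{free2} now give
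\begin{equation}\label{cut}
\|\theta u\|_{L,E+i\eta'}^2\preceq(1+\eta'\rho/k)\|u\|_{L,z}^2,\qquad\eta\le\eta'\le1.
\end{equation}

\emph{Step 3. The induction step.} Let $\sigma'=\sigma_{|a|-1}$, and take $K$ from corollary \ref{split}. For dyadic $R\ge1$ and $\eta'\ge R^{-\nu}$,
\begin{equation}\label{outer}
\|\chi_B(\pi_ex)\chi_{|x^a|\ge KR}\,v\|^2\preceq r^{\sigma'}\|v\|_{L,E+i\eta'}^2.
\end{equation}
Indeed, with $H_{a,\min(D,R)}$ in place of $L$, this follows from the corollary and the induction hypothesis. Lemma \ref{compare} then lets us return to $L$.

Let $R_0$ be the least dyadic number with $R_0^\nu\ge r^{\sigma'}$. Then $R_0\ge r$ and $rR_0\lesssim r^\sigma$. On the set where $\pi_ex\in B$ and $|x^a|\le KR_0$, we have $|y-y_0|\lesssim R_0$. By \eqref{free2}, this set contributes the factor $R_0/k\le rR_0\lesssim r^\sigma$.

Next consider a shell $KR\le|x^a|\le2KR$ with dyadic $R\ge R_0$ and $R^{-\nu}>\eta$. Choose $\theta$ at a scale $\rho\sim R$, equal to $1$ on the part of the shell where $\pi_ex\in B$. Apply \eqref{outer} to $v=\theta u$ with $\eta'=R^{-\nu}$, and then \eqref{cut}. The shell contributes the factor
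\[
r^{\sigma'}(1+R^{1-\nu}/k)\le r^{\sigma'}+r^{\sigma'}R_0^{1-\nu}r\le r^{\sigma'}+rR_0\lesssim r^\sigma.
\]
There are $O(\log(4/\eta))$ such shells. The remaining region is $|x^a|\ge KR$ with $R^{-\nu}\le\eta$, and there \eqref{outer} applies with $\eta'=\eta$.
\end{proof}

Randomness enters only through the next lemma. We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tr}: if $Y_j$ are fixed self-adjoint $J\times J$ matrices and $s^2=\|\sum Y_j^2\|>0$, then
\begin{equation}\label{hoeff}
\mathbb P\Bigl(\Bigl\|\sum\xi_jY_j\Bigr\|\ge\lambda s\Bigr)\le2Je^{-\lambda^2/8}.
\end{equation}

\begin{lemma}\label{random}
Let $1<\nu\le3/2$ and $\nu<2\alpha$. Suppose that, for each bond $e\le a$ whose potential has a nonzero random part, and each $b\le a$ with $e\not\le b$, almost surely
\begin{equation}\label{S}
\|\chi_B(\pi_ex)u\|^2\preceq\|u\|_{b,D,z}^2\qquad\text{for all unit balls $B$ and all $D,z$}.
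\end{equation}
Then almost surely $H_b$ has $(T_\nu)$ for all $b\le a$.
\end{lemma}

\begin{proof}
Suppose $(T_{\nu_0})$ holds for all $b\le a$. We prove $(T_{\nu_1})$ whenever $\nu_0<\nu_1\le\nu$ and $\nu_1<\alpha+\nu_0/2$. Starting from $\nu_0=0$, this reaches $\nu$ in finitely many steps.

By \eqref{elem2} it suffices to take $\eta=D^{-\nu_1}$, and we may assume that $D$ is large. The nonrandom part contributes $O(D^{\nu_1-2\alpha})$. So it remains to estimate
\[
W=\sum_{D<|y_j|\le2D}\xi_j\varphi_j(\pi_ex),
\]
where $\varphi_j$ is $\phi_{e,j}$ or $D^{-1}y\cdot\nabla\phi_{e,j}$. In both cases $|\varphi_j|\lesssim D^{-\alpha}\chi_j$, where $\chi_j$ is the indicator of $B_1(y_j)$.

\emph{Step 1. Distant balls.} There is $K_1$ such that, for every $b\le a$,
\[
\|\chi_j(\pi_ex)u\|^2\preceq\|u\|_{b,D_1,z'}^2\qquad\text{if }|y_j|\ge K_1D_1\text{ and }\operatorname{Im}z'\ge D_1^{-3/2}.
\]
This follows by induction on $|b|$. If $e\not\le b$, it is \eqref{S}. If $e\le b$, then $|x^b|\gtrsim|\pi_ex|$, and corollary \ref{split} applies.

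Take $K_1$ dyadic, $D_1=D/K_1$ and $z'=E+iD_1^{-\nu_0}$. By lemma \ref{compare} and \eqref{elem2},
\begin{equation}\label{loc}
\|\chi_j(\pi_ex)u\|^2\preceq\|u\|_{b,D,z'}^2\lesssim D^{\nu_1-\nu_0}\|u\|_{b,D,z}^2\qquad\text{for }|y_j|>D.
\end{equation}

\emph{Step 2. Concentration.} Let $A=|H_{b,D}-z|$, and let $G$ be the ball $|x|\le C_1D^2$, with $C_1$ a large constant. Put
\[
Y=A^{-1/2}\chi_GWA^{-1/2}=\sum\xi_jY_j.
\]
The operators $Y_j$ depend only on the variables $\xi_i$ with $|y_i|\le D$, and we condition on these. By \eqref{loc}, $\|\chi_j(\pi_ex)A^{-1}\chi_j(\pi_ex)\|\preceq D^{\nu_1-\nu_0}$. Hence
\[
s^2:=\Bigl\|\sum Y_j^2\Bigr\|\preceq D^{\nu_1-\nu_0}\,\|A^{-1}\|\,\Bigl\|\sum\varphi_j^2\Bigr\|_\infty\lesssim D^{2\nu_1-\nu_0-2\alpha},
\]
which is a negative power of $D$.

To reduce to matrices, let $\Pi$ average over those cubes of a grid of side $D^{-4}$ that meet $G$. Let $P$ be the orthogonal projection onto the range of $A^{-1/2}\Pi$. Its rank is at most $D^C$, and $\Pi A^{-1/2}(1-P)=0$. Poincar\'e's inequality and \eqref{elem} give $\|\chi_GA^{-1/2}(1-P)\|\lesssim D^{-4}\eta^{-1/2}$. So $\|Y-PYP\|\lesssim D^{-2}$.

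Apply \eqref{hoeff} to $PYP$ with $\lambda=\log D$, for all $b\le a$ and all $E$ in an $\eta$-net of $[-E_0,E_0]$. The total failure probability is at most $D^Ce^{-(\log D)^2/8}$, which is summable. Moving $E$ by $\eta$ changes $A$ by at most a factor $2$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{ball}
|\la v,Wu\ra|\lesssim D^{-\eps}\|v\|_{b,D,z}\|u\|_{b,D,z}
\end{equation}
for all $b\le a$, all $|E|\le E_0$, and all $u,v$ supported in $G$.

\emph{Step 3. Removing the ball.} Take a smooth partition $\sum J_k^2=1$ of $X$ at scale $D^2\ge1/\eta$. Fix $b$ with $e\le b$. For each $k$, consider the bonds $e'\le b$ for which $|\pi_{e'}x|\le3D$ somewhere on $\supp J_k$, and let $X_c$ be the intersection of their kernels.

On $\supp J_k$ the potentials of $H_{b,D}$ and $H_{c,D}$ agree, and $|x^c|\lesssim D^2$. Also $WJ_k=0$ unless $e\le c$. If $e\le c$, then $W$ and $H_{c,D}$ are invariant under translations along $X_c$, and such a translation moves $\supp J_k$ into $G$. So \eqref{ball} holds for $J_ku$ and $J_kv$, with $c$ in place of $b$. Summing over $k$ and using lemma \ref{norms}(b), we get $[W]_{b,D,z}\lesssim D^{-\eps}$.
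\end{proof}

\begin{proof}[Proof of theorem \ref{tails}]
Suppose first that
\begin{equation}\label{cond}
\sigma_{n-1}\le d\qquad\text{for some }\nu\in(1,3/2]\text{ with }\nu<2\alpha.
\end{equation}
We prove $(T_\nu)$ for $H_a$ by induction on $|a|$. If $e\le a$, $b\le a$ and $e\not\le b$, then $b<a$ and $|b|\le n-1$. So theorem \ref{smooth} and the induction hypothesis give \eqref{S}, and lemma \ref{random} applies.

Condition \eqref{cond} holds in the setting of theorem \ref{thA}. If $N\le d$, then $\sigma_{n-1}\le n+1=N\le d$ for every $\nu>1$. If $\nu=d/(d-1)$, then $\sigma_k<d$ for all $k$ by induction. Thus $\sigma_{n-1}<d$ also for slightly smaller $\nu$, and such $\nu$ is allowed when $2\alpha\ge d/(d-1)$.

In theorem \ref{thB}, only the bonds $\pi_ex=\text{const}\cdot x_i$ have a random part. For such a bond, $e\not\le b$ means that the cluster $\mathcal C$ containing $i$ does not contain the origin. Then $H_{b,D}=h+h'$, where $h$ acts on the particles of $\mathcal C$ and $h'$ acts on the others.

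The operator $h$ contains only the nonrandom potentials $V_{ij}$, which have $(T_\nu)$ for all $\nu<d/(d-1)$. Apply theorem \ref{smooth} to the system formed by the particles of $\mathcal C$, with zero external field and $\nu$ close to $d/(d-1)$. This gives \eqref{S} for $h$. The estimate is trivial for large negative $E$, so it holds uniformly for $E$ bounded above. Since $h'$ is bounded below, the spectral theorem for $h'$ gives \eqref{S} for $H_{b,D}$. Now lemma \ref{random} applies with any $\nu$ such that $1<\nu<\min(2\alpha,d/(d-1))$.
\end{proof}

\section{Part 2. Wave operators and asymptotic completeness}

\subsection{Formulation of main result}

This part is deterministic. Together with theorem \ref{tails}, the following result proves theorems \ref{thA} and \ref{thB}.

\begin{theorem}\label{main}
Let $H$ be given by \eqref{general}, and suppose that every $H_a$ has $(T_\nu)$ for some $\nu>1$. Then $H$ is asymptotically complete.
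\end{theorem}

We may assume $\nu<2\alpha$. The hypothesis passes to each subsystem $H^a$: decompose in $p_a$, and use continuity of the fibers at $p_a=0$. So the lemmas below apply to the subsystems too.

We first show that states orthogonal to the eigenvectors leave the origin at a linear rate. Then we adapt Graf's propagation estimate \cite{G}.

\subsection{The virial estimate}

Let $x^e$ be the projection of $x$ onto $X_e^\perp$, and define
\[
Q_D[u]=2\|\nabla u\|^2+\sum_e\int V_{e,D}(\pi_ex)\operatorname{div}(x^e|u|^2)\,dx.
\]
For finite $D$ this form is bounded on $\cH^1$ and bounded below on $L^2$. It replaces the commutator of $H$ with the generator of dilations.

\begin{lemma}\label{virial}
Let $|\lambda|\le E_0$ and $\|u\|=1$. If $u\in\cH^2$ is supported in $|x|\le R$, where $R\ge1$, and $\delta=R\|(H-\lambda)u\|\le1$, then $|Q_D[u]|\lesssim\delta+D^{-\eps}$. If $Hu=\lambda u$, then $|Q_D[u]|\lesssim D^{-\eps}$.
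\end{lemma}

\begin{proof}
In the first case $\|u\|_{\cH^2}\lesssim1$. With the untruncated potentials,
\[
Q_\infty[u]=2\operatorname{Re}\la(H-\lambda)u,(x\cdot\nabla+\tfrac12\dim X)u\ra=O(\delta).
\]
The difference $Q_{2D'}[u]-Q_{D'}[u]$ vanishes unless $D'\lesssim R$. Its nonrandom part is $O((D')^{1-2\alpha})$. Its random part is $-D'\sum_e\la u,Z_{e,D'}(\pi_ex)u\ra$. Take $z=\lambda+i/D'$. By $(T_\nu)$, lemma \ref{compare} and \eqref{elem}, the random part is at most
\[
C(D')^{1-\eps}\|u\|_{H,z}^2\lesssim(D')^{1-\eps}(1/R+1/D')\lesssim(D')^{-\eps}.
\]
Sum over $D'\ge D$.

For an eigenvector, apply this to the normalization of $u_R=\theta(x/R)u$, where $\theta\in C_c^\infty$ equals $1$ near $0$. As $R\to\infty$, we have $R\|(H-\lambda)u_R\|\to0$ and $u_R\to u$ in $\cH^1$.
\end{proof}

Let $\Sigma_a$ be the closure of the set of eigenvalues of all $H^b$ with $b\le a$. Put $\Sigma=\Sigma_*$ and $\mathcal T=\bigcup_{b<*}\Sigma_b$. The next lemma is the Mourre estimate of \cite{PSS} for $Q_D$, and its proof follows Froese and Herbst \cite{FH}.

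\begin{lemma}\label{mourre}
Let $\lambda\le E_0$, $\|u_k\|=1$ and $\|(H-\lambda)u_k\|\to0$. Then, for every finite $D$,
\begin{equation}\label{M1}
\liminf Q_D[u_k]\ge2\dist(\lambda,\Sigma)-CD^{-\eps}.
\end{equation}
If $u_k\to0$ weakly, then $\Sigma$ can be replaced by $\mathcal T$. The set $\Sigma$ is countable.
\end{lemma}

\begin{proof}
We use induction on $n$. For $X=\{0\}$ we have $\Sigma=\{0\}$, and \eqref{M1} is trivial.

Let $b<*$, and let $Q_D^b$ be the form for $H^b$. Fix $D$ and $\delta>0$. There is $K$ such that, for all $\lambda\le E_0$ and all unit vectors $u\in\cH^2(X^b)$,
\begin{equation}\label{M2}
Q_D^b[u]+K\|(H^b-\lambda)u\|^2\ge2\dist(\lambda,\Sigma_b)-CD^{-\eps}-\delta.
\end{equation}
Otherwise take counterexamples $u_K,\lambda_K$ with $K\to\infty$. Since $Q_D^b$ is bounded below and $\dist(\lambda,\Sigma_b)\le|\lambda|$, the $\lambda_K$ stay bounded. A convergent subsequence contradicts \eqref{M1} for $H^b$.

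Decompose in $p_b$ and use $p_b^2+\dist(\lambda-p_b^2,\Sigma_b)\ge\dist(\lambda,\Sigma_b)$. This shows that \eqref{M2} also holds on $L^2(X)$, for $H_b$ and its form $Q_{b,D}$.

Suppose $u_k\to0$ weakly. The sequence is bounded in $\cH^2$, so it tends to $0$ in $\cH^1_{\rm loc}$. Take a smooth partition $\sum_{b\le*}J_b^2=1$. Here $J_*$ has compact support, and for $b<*$ the function $J_b$ is supported in $\Omega_b$ and is homogeneous of degree zero for $|x|\ge1$. Put $u_{k,b}=J_b(x/R)u_k$. For large $R$,
\[
Q_D[u_k]=\sum_{b<*}Q_{b,D}[u_{k,b}]+O(R^{-2})+o(1),\qquad\limsup_k\|(H_b-\lambda)u_{k,b}\|\lesssim R^{-1/2}.
\]
Apply \eqref{M2}, and let $k\to\infty$, then $R\to\infty$, then $\delta\to0$. This proves the claim with $\mathcal T$.

In general, pass to a subsequence and write $u_k=\psi+w_k$, where $H\psi=\lambda\psi$ and $w_k\to0$ weakly in $\cH^2$. If $\lambda\notin\Sigma$, then $\psi=0$ and we are done. If $\lambda\in\Sigma$, use $Q_D[u_k]=Q_D[\psi]+Q_D[w_k]+o(1)$, lemma \ref{virial}, and the case just proved. This gives \eqref{M1}.

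Finally, orthonormal eigenvectors whose eigenvalues tend to $\lambda\notin\mathcal T$ would contradict lemma \ref{virial} for large $D$. So eigenvalues accumulate only at $\mathcal T$, which is countable by induction.
\end{proof}

\begin{lemma}\label{escape}
If the spectral support of $u$ is compact and disjoint from $\Sigma$, then
\[
\lim_{\delta\to0}\limsup_{T\to\infty}\frac1T\int_T^{2T}\|\chi_{|x|\le\delta T}\,e^{-itH}u\|^2dt=0.
\]
\end{lemma}

\begin{proof}
Let $I$ be a compact neighborhood of the spectral support, disjoint from $\Sigma$. For $\lambda\in I$, $R\ge1$ and $v\in\cH^2$ supported in $|x|\le R$, we have
\[
\|v\|\lesssim R\|(H-\lambda)v\|.
\]
Indeed, a sequence of counterexamples would violate either lemma \ref{virial} or \eqref{M1} for large $D$.

Now take any $v\in\cH^2$ and an integer $l\ge1$. One of the shells $2^iR\le|x|\le2^{i+1}R$, $0\le i<l$, carries at most $1/l$ of $\|v\|_{\cH^1}^2$. Cutting $v$ off in that shell gives
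\begin{equation}\label{obs}
\|\chi_{|x|\le R}v\|^2\lesssim4^lR^2\|(H-\lambda)v\|^2+l^{-1}\|v\|_{\cH^1}^2.
\end{equation}
Choose a Schwartz function $\zeta$ with compactly supported Fourier transform and $|\zeta|\ge1$ on $[1,2]$. The vector $v_\lambda=\int\zeta(t/T)e^{it(\lambda-H)}u\,dt$ has spectral support within $O(1/T)$ of $\lambda$. For large $T$ it vanishes unless $\lambda\in I$. Apply \eqref{obs} to $v_\lambda$ with $R=\delta T$, and integrate in $\lambda$. By Plancherel's theorem, the time average in the lemma is $O(4^l\delta^2+1/l)$. Let $\delta\to0$ and then $l\to\infty$.
\end{proof}

\subsection{Auxiliary results on the evolution}

From now on $T$ is dyadic, and $D=D(T)$ is the least dyadic number with $D^\nu\ge T$. Note that $D/T\to0$.

\begin{lemma}\label{prop}
If $u=\chi_{(-\infty,E_1]}(H_a)u$ and $0\le t\le T$, then
\[
\|(e^{-itH_a}-e^{-itH_{a,D}})u\|_{\cH^1}\le C(E_1)T^{-\eps}\|u\|.
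\]
\end{lemma}

\begin{proof}
Both evolutions are uniformly bounded in $\cH^2$, so by interpolation it suffices to bound the $L^2$ norm. Let $L=H_a$, $L'=H_{a,D}$ and $W=L-L'$, and take $\|u\|=\|v\|=1$. By Duhamel's formula and Plancherel's theorem, we must estimate $\int\la v_E,Wu_E\ra dE$, where
\[
u_E=\int_0^te^{is(E-L)}u\,ds,\qquad v_E=\int_0^te^{is(E-L')}v\,ds.
\]
Put $\eta=1/T$, and choose $E_0$ larger than $|E_1|+|\inf\sigma(L)|+1$. Since $|\int_0^te^{is\lambda}ds|\lesssim|\lambda+i\eta|^{-1}$,
\[
\int_{|E|\le E_0}\bigl(\|u_E\|_{L,z}^2+\|v_E\|_{L',z}^2\bigr)dE\lesssim\log(4T).
\]
By lemma \ref{compare}, the range $|E|\le E_0$ contributes $O(T^{-\eps})$.

On the remaining range, $\int\|u_E\|^2dE\lesssim1$ and $\int\|v_E\|^2dE\le2\pi T$. Its contribution is therefore $O(\|W\|T^{1/2})=O(T^{1/2-\alpha/\nu})$, and $\nu<2\alpha$.
\end{proof}

We use admissible functions and the cones $\Omega_b$ for $a=*$. Put $\omega=2p-x/t$ and
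\[
\Phi_g(t)=g(x/t)+\tfrac12\bigl(\nabla g(x/t)\cdot\omega+\omega\cdot\nabla g(x/t)\bigr).
\]
This is the free Heisenberg derivative of $tg(x/t)$, and a direct computation gives
\begin{equation}\label{heis}
\partial_t\Phi_g+i[p^2,\Phi_g]=t^{-1}\,\omega\cdot\nabla^2g(x/t)\,\omega-t^{-3}(\Delta^2g)(x/t).
\end{equation}
If $g$ is admissible, $T$ is large and $T\le t\le2T$, then $\Phi_g(t)$ commutes with every $V_{e,D}(\pi_ex)$. The limits in the next lemma are of the type introduced by Deift and Simon \cite{DS}.

\begin{lemma}\label{ds}
Let $g\in C_c^\infty(\Omega_b)$ be admissible, and let $(L,L')$ be $(H,H_b)$ or $(H_b,H)$. Let $u$ have bounded spectral support for $L$, and put $u(t)=e^{-itL}u$. Then $e^{itL'}\Phi_g(t)u(t)$ converges as $t\to+\infty$, and
\begin{equation}\label{ces}
\lim_{T\to\infty}\frac1T\int_T^{2T}\|(\Phi_g(t)-g(x/t))u(t)\|^2dt=0.
\end{equation}
\end{lemma}

\begin{proof}
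For $T\le t<2T$, let $\tilde u(t)$ be the result of evolving $u(T)$ for time $t-T$ with $L$ truncated at $D(T)$. By lemma \ref{prop}, $\|\tilde u(t)-u(t)\|_{\cH^1}\lesssim t^{-\eps}\|u\|$. Take $m$ from lemma \ref{graf}(b), and put
\[
\Gamma(t)=t^{-1/2}\chi_{\supp g}(x/t)\,(\nabla^2m(x/t))^{1/2}\,\omega.
\]
The operators $\Phi_m(t)$ are uniformly bounded from $\cH^1$ to $L^2$. By \eqref{heis} and the convexity of $m$,
\[
\int_T^{2T}\|\Gamma\tilde u\|^2dt\le\la u(t),\Phi_m(t)u(t)\ra\Big|_T^{2T}+CT^{-\eps}\|u\|^2.
\]
(For the truncated evolution, one computes with data $u_0$ satisfying $xu_0\in L^2$ and then passes to the limit in $\cH^1$.) Summing over $T\ge T_0$, with $T_0$ large, gives
\begin{equation}\label{grafest}
\int_{T_0}^\infty\|\Gamma\tilde u\|^2dt\lesssim\|u\|^2.
\end{equation}
By lemma \ref{graf}(b), $\|(\Phi_g-g(x/t))\tilde u\|\lesssim t^{1/2}\|\Gamma\tilde u\|+t^{-1}\|u\|$. This yields \eqref{ces}.

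Let $v=\chi_{(-\infty,E_1]}(L')v$. Define $v(t)$ and $\tilde v(t)$ using $L'$, so that \eqref{grafest} holds for $\tilde v$ as well. For large $t$, the truncated potentials of $L$ and $L'$ agree on $\supp g(x/t)$. Hence, on each dyadic interval, \eqref{heis} and lemma \ref{graf}(b) give
\[
\Bigl|\frac d{dt}\la\tilde v,\Phi_g\tilde u\ra\Bigr|\lesssim\|\Gamma\tilde v\|\,\|\Gamma\tilde u\|+t^{-3}\|v\|\,\|u\|.
\]
The jumps at the dyadic points are summable. So for $t'>t\ge T_0$,
\[
\Bigl|\la v(s),\Phi_g(s)u(s)\ra\Big|_t^{t'}\Bigr|\le C(E_1)\|v\|\Bigl(\Bigl(\int_t^\infty\|\Gamma\tilde u\|^2ds\Bigr)^{1/2}+t^{-\eps}\|u\|\Bigr).
\]
Thus $\chi_{(-\infty,E_1]}(L')e^{itL'}\Phi_gu(t)$ converges in norm. The vectors $\Phi_gu(t)$ are bounded in $\cH^1$. So the part with $L'>E_1$ is $O(E_1^{-1/2})$ uniformly in $t$, and we let $E_1\to\infty$.
\end{proof}

\subsection{Proof of the main theorem}

By complex conjugation, it is enough to consider $t\to+\infty$.

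\emph{Existence and orthogonality.} For $a=*$ the limit \eqref{wave} is $P_*$. Let $a<*$, and take $u=\psi\otimes f$. Here $\psi$ is an eigenvector of $H^a$, and the Fourier transform of $f$ is smooth and compactly supported in $X_a\cap\Omega_a$. Such vectors span a dense subspace of $\operatorname{Ran}P_a$.

Let $K\subset X_a\cap\Omega_a$ be the compact set of velocities $2p_a$ present in $f$. By stationary phase, $e^{-itH_a}u$ and its gradient tend to $0$ in $L^2$ on the set where $x/t$ lies outside any given neighborhood of $K$. Take an admissible $g\in C_c^\infty(\Omega_a)$ equal to $1$ near $K$. Then $(\Phi_g-1)e^{-itH_a}u\to0$, and lemma \ref{ds} shows that $W_a^+u$ exists.

The sets $X_a\cap\Omega_a$ are pairwise disjoint, and eigenvectors of $H$ concentrate at $x/t=0$. So the ranges of the $W_a^+$ are orthogonal. Let $\mathcal R$ be their sum, which is closed.

\emph{Completeness.} We use induction on $n$, and assume that $H^b$ is complete for all $b<*$. Then for every $v\in L^2(X)$ there are $v_c\in\operatorname{Ran}P_c$, $c\le b$, with $e^{-itH_b}v-\sum_ce^{-itH_c}v_c\to0$. Hence
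\begin{equation}\label{chain}
\lim_{t\to\infty}e^{itH}e^{-itH_b}v\in\mathcal R\qquad\text{for }b<*.
\end{equation}

The eigenvectors of $H$ lie in $\mathcal R$, and $\Sigma$ is closed and countable. So it suffices to prove that $u\in\mathcal R$ whenever the spectral support of $u$ is compact and disjoint from $\Sigma$. Put $u(t)=e^{-itH}u$ and fix $\beta>0$.

For $u'\in C_c^\infty$ we have $\|xe^{-itH}u'\|\le\|xu'\|+Ct\|u'\|_{\cH^1}$. By density, there is $K$ such that $\|\chi_{|x|\ge Kt}u(t)\|\le\beta$ for all large $t$. By lemma \ref{escape}, there is $\delta>0$ such that, for large $T$,
\[
\frac1T\int_T^{2T}\|\chi_{|x|\le\delta t}u(t)\|^2dt\le\beta^2.
\]
Take the functions $g_b$ of lemma \ref{graf}(a) for the set $\{\delta\le|x|\le K\}$. By \eqref{ces}, there are times $t_k\to\infty$ with
\[
\Bigl\|u(t_k)-\sum_{b<*}\Phi_{g_b}(t_k)u(t_k)\Bigr\|\le3\beta.
\]
By lemma \ref{ds}, $\Phi_{g_b}(t)u(t)=e^{-itH_b}v_b+o(1)$ for some $v_b$. Apply $e^{it_kH}$ and use \eqref{chain}. This gives $\dist(u,\mathcal R)\le3\beta$. Since $\beta$ is arbitrary, $u\in\mathcal R$. \qed

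\medskip
The following questions remain open to us.
\begin{itemize}
\item[1.] Does theorem \ref{thA} hold for all $N$ when $\alpha>1/2$? By theorem \ref{main} and lemma \ref{random}, it would suffice to prove \eqref{S}. One would have to follow slow clusters of size $R$ for times longer than $R^{2\alpha}$.
\item[2.] Does theorem \ref{thB} hold for Coulomb interactions, with modified wave operators?
\item[3.] What happens for $d=1,2$?
\end{itemize}

\section{Examples}

\begin{itemize}
\item The random potential of \cite{Den04,Den17} is
\[
V(y)=\sum_ja_j\xi_j\phi(y-y_j),
\]
where $\phi$ is a smooth bump supported in the unit ball and $|y_i-y_j|\ge2$ for $i\ne j$. It belongs to $\cP(\alpha)$ if $|a_j|\lesssim\la y_j\ra^{-\alpha}$. Theorem \ref{thB} with $N=1$ shows that the Schr\"odinger wave operators for $V$ almost surely exist and are complete when $\alpha>1/2$. In $\R^3$ the same holds for any number of particles in the field $V$, if they interact through bounded potentials $O(|y|^{-3/2})$.

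\item Take $a_j=\la y_j\ra^{-\alpha}$ with $\alpha<1$, and $\xi_j=\pm1$. Then $V$ oscillates by about $|y_j|^{-\alpha}$ on each ball $B_1(y_j)$. So it is not the sum of a short-range potential and one with gradient $O(|y|^{-1})$, and the theorems of \cite{SS,Der} do not cover it. By theorem \ref{thA}, $N$ particles in $\R^3$ with the common pair potential $V$ are almost surely asymptotically complete if $\alpha\ge3/4$. For three particles, $\alpha>1/2$ suffices.

\item The proof works for every operator \eqref{general} that satisfies \eqref{cond}. This includes systems in which both the external field and the pair forces are random. It also gives intermediate exponents. For four particles in $\R^3$, condition \eqref{cond} reads $1+\nu^{-1}+2\nu^{-2}\le3$, which allows every $\alpha>(1+\sqrt{17})/8\approx0.64$.
\end{itemize}

\end{document}
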